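\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ov}{\overline}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\df}{df}
\DeclareMathOperator{\Div}{Div}
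\DeclareMathOperator{\Frac}{Frac}
\title{A stable field that is not separably closed}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We construct a field $K$ with $\ov\Q\subset K\subset\mathbb C_p$ that is stable but not algebraically closed. With the $p$-adic valuation, $K$ is NIP and not henselian. This disproves the stable fields conjecture, the Shelah conjecture, the henselianity conjecture, and Johnson's generalized henselianity conjecture. The construction is unconditional. Its main ingredient is a uniformity theorem for finite covers over fields that carry a product formula and a compatible derivation.
\end{abstract}

\section{Introduction}
In this paper, a structure is called \emph{stable} or \emph{NIP} if its complete theory is; see \cite{pillay,simon} for background. After the introduction, all fields have characteristic 0.

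Much of the model theory of fields is organized around the following conjectures.
\begin{conjecture}[Stable fields conjecture]\label{c1}
Every infinite stable field is separably closed.
\end{conjecture}
\begin{conjecture}[Shelah conjecture]\label{c2}
Every infinite NIP field is separably closed, real closed, or has a non-trivial definable henselian valuation.
\end{conjecture}
\begin{conjecture}[Henselianity conjecture]\label{c3}
Every NIP valued field is henselian.
\end{conjecture}
\begin{conjecture}[Generalized henselianity conjecture \cite{noeth}]\label{c4}
Every NIP integral domain is a henselian local ring.
\end{conjecture}
Conjecture~\ref{c1} holds for large fields \cite{jtwy} and strongly stable fields \cite{strong}. Conant, Freitag, Terry, and Ye recently proved it in positive characteristic \cite{cfty}. The best known candidate for a counterexample, $\mathbb C(t)$, turned out to be unstable \cite{cfty,df}. Conjectures~\ref{c2}--\ref{c4} hold in finite dp-rank \cite{dp6,noeth}, and Conjectures~\ref{c3} and~\ref{c4} hold in positive characteristic \cite{fp}. Conjecture~\ref{c2} implies Conjecture~\ref{c3} \cite{hhj}. In \cite{source}, Johnson recasts Conjecture~\ref{c4} in terms of definable field topologies and asks how it relates to Conjecture~\ref{c2}.

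We show that one field refutes all four conjectures.
\begin{theorem}[= Theorem~\ref{main}]\label{intro}
Let $K_0$ be a countable algebraically closed field of characteristic 0 with a non-trivial real valuation $v$. There is a countable field $K$ between $K_0$ and its completion such that:
\begin{enumerate}
\item The pair of fields $(K,K_0)$ is stable.
\item The structure $(K,K_0,v)$ is NIP.
\item $K$ contains non-squares arbitrarily close to 1.
\end{enumerate}
\end{theorem}
\begin{corollary}
Conjectures~\ref{c1}--\ref{c4} are false. There is an NIP integral domain that is not local, and an NIP expansion of a field with two independent definable field topologies.
\end{corollary}
\begin{proof}
The field $K$ is not algebraically closed, and it contains $\sqrt{-1}$. Being stable, it defines no non-trivial valuation. By (3), $v$ is not henselian. The second sentence then follows from \cite[Theorem~1.17]{source}.
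\end{proof}

\subsection{Strategy}
We build $K$ by adjoining generic points of varieties, as in Hrushovski's constructions \cite{hr} and the curve-excluding fields of Johnson and Ye \cite{cxf}. The problem is to decide which varieties should get points. The projective line must, but the curves $y_i^2=x-a_i$ $(i\le n)$ cannot all get points, or the independence property would follow. Theorem~\ref{class} supplies a suitable class $\cF$ of regular field extensions. Its key property is that if $B/E$ is in $\cF$ and $B_0/E_0$ is an elementary substructure, then $B/EB_0$ is in $\cF$. In particular, $EB_0$ must be algebraically closed in $B$.

Since $\cF$ contains the ultrapowers of $\mathbb C(t)/\mathbb C$, this is a uniform Diophantine statement, of the kind that Caporaso, Harris, and Mazur deduce from Lang's conjecture \cite{chm}. We avoid Lang's conjecture by never describing $\cF$ geometrically. We generate it instead from fields with a product formula and a derivation preserving almost every valuation ring. Sections~\ref{s2}--\ref{s6} prove the required uniformity for such fields (Theorem~\ref{covers}). Sections~\ref{s7}--\ref{s9} construct $\cF$, and Section~\ref{s10} constructs $K$.

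We use the globally valued fields of Ben Yaacov, Destic, Hrushovski, and Szachniewicz \cite{gvf}, and the slope theory of Chen and Moriwaki \cite{cm}. Several arguments adapt older ideas. Definition~\ref{closed} is modeled on Zhang's inequality \cite{zhang}, Lemma~\ref{small} on the equidistribution of small points \cite{yuan}, and Proposition~\ref{malm} on Malmquist's theorem about first-order differential equations. The use of Wronskians goes back to Cartan, and the use of derivations on function fields to Manin. For other uniform bounds over function fields obtained with ultraproducts, see \cite{ly}.

\subsection{Notation}
We write $\ov E$ for the algebraic closure, and $A\perp_EB$ if $E(A)$ and $E(B)$ are linearly disjoint over $E$. The \emph{locus} of a tuple over $E$ is the variety given by its ideal of relations over $E$. Thus $A\perp_EB$ says that the locus of $A$ over $E(B)$ is defined over $E$. When $E(A)/E$ is regular, this is the same as algebraic independence.

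A \emph{subpair} of $B/E$ is an extension $B'/E'$ with $B'\subseteq B$, $E'\subseteq E$, and $B'\perp_{E'}E$. We regard extensions as structures with a predicate for $E$ and symbols for linear independence and linear coordinates over $E$, so that substructures are subpairs. A \emph{base change} of $B/E$ is an extension $E'B/E'$ where $E'\perp_EB$ \emph{and $E'/E$ is regular}.

\section{Heights and derivations}\label{s2}
\begin{definition}
A \emph{height structure} on a field $F$ is a measure space, whose points are called \emph{places}, with integrable functions $w\mapsto w(f)$ for $f\in F^\times$. We require that $\int w(f)=0$, and that each instance of the axioms for a valuation trivial on $\Q$ holds almost everywhere. We then call $F$ a \emph{height field}.
\end{definition}
These are the globally valued fields without archimedean places. Put $|f|_w=e^{-w(f)}$. For a non-zero finite tuple $\lambda$, put $|\lambda|_w=\max_i|\lambda_i|_w$ and $h(\lambda)=\int\log|\lambda|_w\ge0$. This depends only on the $\Q$-span of $\lambda$, and $h(\lambda\lambda')=h(\lambda)+h(\lambda')$, where $\lambda\lambda'$ is the tuple of products. Put $\hgt(f)=h(1,f)$. Then $h(\lambda)$ is the supremum of $\hgt(f/g)$ over $f,g$ in the $\Q$-span of $\lambda$, so $\hgt$ determines $h$. The elements of height zero form a relatively algebraically closed subfield $F^0$. Let $\Div(F)$ be the $\Q$-vector lattice generated by the functions $w\mapsto w(f)$.

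\begin{fact}[\cite{gvf}]\label{gvffact}
\begin{enumerate}
\item Up to rescaling places, a height structure is determined by $h$, and amounts to a positive functional on $\Div(F)$ that kills each $w(f)$.
\item If $F$ is countable, almost every place is a valuation. If $E\subseteq F$, the measure on the places non-trivial on $E$ disintegrates into probability measures over the places of $E$.
\item The elements of bounded height in an ultraproduct of height fields form a height field.
\item A height structure has a unique Galois-invariant extension to $\ov F$.
\end{enumerate}
\end{fact}
We call the restriction of (4) to an algebraic extension of $F$ the \emph{invariant} structure. Arguments with individual places are always carried out in countable subfields.

\begin{definition}
A derivation $\partial$ on a height field is \emph{integral} if $w(\partial f)\ge2\min(0,w(f))$ almost everywhere, for each $f$. Equivalently, $\partial$ preserves almost every valuation ring, or $h(1,f^2,\partial f)=2\hgt(f)$ for all $f$. We then speak of a \emph{differential height field}. Its field of constants is $F^\partial$.
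\end{definition}
\begin{lemma}
If $\partial$ preserves the ring of a non-trivial real valuation $w$, then one of the following holds:
\begin{itemize}
\item $w$ is \emph{logarithmic}: $w(\partial f)\ge w(f)$ for all $f$.
\item $w$ is \emph{transversal}: it is discrete, with uniformizer $\pi$, and $w(\partial f)=w(f)-w(\pi)$ whenever $w(f)\ne0$.
\end{itemize}
\end{lemma}
\begin{proof}
Suppose $w(\partial f/f)=-\alpha<0$, so $w(f)\ne0$. If $w(g)\ne0$, choose non-zero integers $m,n$ with $0\le w(g^n/f^m)<\alpha$. The logarithmic derivative of $g^n/f^m$ has value greater than $-\alpha$, so $w(\partial g/g)=-\alpha$. Hence no value lies strictly between $0$ and $\alpha$.
\end{proof}
\begin{remark}\label{kinds}
If $w$ is non-trivial on a differential subfield, it is of the same kind there. In the transversal case it also has the same value group there, and it is trivial on constants. A derivation $\xi$ with $|\xi f|\le|f|$ is called \emph{contractive}. In residue characteristic 0, contractive derivations remain contractive on algebraic extensions \cite{temkin}, \cite[Proposition~5.6]{hubner}. So $\partial$ stays integral on an algebraic extension exactly when almost every transversal place is unramified. In particular, we may always adjoin $\ov{F^0}$ and $\ov{F^\partial}$.
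\end{remark}

A \emph{bundle} over a height field $E$ is an adelic vector bundle in the sense of \cite{cm}. That is, it is a finite-dimensional space $W$ with a measurable family of ultrametric norms, at integrable distance from the norms given by a basis. Its degree is $-\int\log\|\omega\|_w$ for $0\ne\omega\in\det W$, and is additive in exact sequences. Its slope is $\mu=\deg/\dim$. We write $\mu_{\max}$ for the largest slope of a subbundle, and $\mu_{\min}$ for the least slope of a quotient.
\begin{fact}[{\cite[Chapter~5]{cm}}]\label{tensor}
$\mu_{\min}(V\otimes W)\ge\mu_{\min}(V)+\mu_{\min}(W)$. Dually, $\mu_{\max}$ is subadditive.
\end{fact}
A \emph{lattice} is a bundle whose unit balls are generated by a fixed tuple in $W$, divided by the fractional ideal generated by a fixed tuple in $E$. Subbundles, quotients, and tensor products of lattices are lattices.

Now let $W$ be a subspace of a height field $B\supseteq E$. Put
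\[h(W)=\int\log\sup_{0\ne f\in W}\frac{|f|_w}{\|f\|_w},\qquad \df(W)=h(W)-\mu(W),\]
using the trivial norm at places trivial on $E$. We call $\df(W)$ the \emph{defect}. If $W$ has dimension $r$ and is generated by a tuple $\lambda$, then $\df(W)=h(\lambda)-h(\wedge\lambda)/r$. Here $\wedge\lambda$ is the tuple of $r$-fold wedges of entries of $\lambda$, a projective point over $E$. Dividing by a fractional ideal does not change the defect.

\begin{definition}\label{closed}
$E$ is \emph{closed} in $B$, written $E\le B$, if every lattice over $E$ inside $B$ has non-negative defect.
\end{definition}
Closedness passes to subpairs and to directed unions of closed subfields.
\begin{lemma}\label{basic}
\begin{enumerate}
\item If $E\le B$, every bundle over $E$ inside $B$ has non-negative defect.
\item If $B$ has infinitely many height-preserving copies that are linearly disjoint over $E$ in some height field, then $E\le B$. The same holds if $B/E$ is algebraic with the invariant structure.
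\item In a differential height field, $B^\partial\le B$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Suppose $\df(W)<0$. Passing to the maximal destabilizing subbundle, assume $\mu_{\min}(W)>h(W)$. By approximation, assume that the norms are generated by finitely many vectors with weights in $\Div(E)$. By Fact~\ref{tensor}, the image of $W^{\otimes d}$ in $B$ has defect at most $-\eta d$ for some $\eta>0$. Rounding its weights gives a lattice, and changes the defect by $O(1)$.

(2) Choose $r$ copies, or conjugates, of $\lambda$ that form a matrix of rank $r$. Its maximal minors represent $\wedge\lambda$, so $h(\wedge\lambda)\le rh(\lambda)$.

(3) The point $\wedge\lambda$ is represented by Wronskians. These are homogeneous of degree $r$ and are integral when $\lambda$ is, so they have absolute value at most $|\lambda|_w^r$.
\end{proof}
We also use the following consequence of the division algorithm for Gr\"obner bases.
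\begin{fact}\label{groebner}
For each ideal $I$ in a polynomial ring over $E$ there is a finite tuple $a$ in $E$ with the following property. Modulo $I$, each monomial of degree at most $d$ is a combination of standard monomials of degree at most $d$, whose coefficients are polynomials in $a$ over $\Q$ of degree $O(d)$.
\end{fact}

\section{Grids and copies}
In this section we prove a criterion for non-negative defect, and a converse to Lemma~\ref{basic}(2).
\begin{lemma}\label{grid}
Let $A$ be a subfield of a height field, and let $\lambda_{kl}$ $(k,l\in\mathbb N)$ be finite tuples. Suppose that the linear relations of $\lambda_{kl}$, over the field generated by $A$ and the other tuples, are spanned by vectors whose entries are fixed polynomials over $\Q$ in finite tuples $u_k,v_l$ from $A$. Suppose that the rank $r$ and the numbers $h(\lambda_{kl})$ and $h(\wedge\lambda_{kl})$ do not depend on $(k,l)$. Then $h(\wedge\lambda_{kl})\le rh(\lambda_{kl})$.
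\end{lemma}
\begin{proof}
Fix $\beta>0$. For a finite-dimensional $\Q$-space $V$, let $Z(V)$ be the supremum of $e^{-\beta h(V')}\dim V'$ over non-zero $V'\subseteq V$. Let $\lambda$ be one of the tuples, and let $V$ be spanned by a product of some of the others. Order $\lambda$ so that its first $r$ entries are independent. For $j>r$, put $\delta_j=h(\wedge\lambda_{\le j})-h(\wedge\lambda_{<j})\ge0$. Then $\sum\delta_j=h(\wedge\lambda)$.

For $V'\subseteq V$, put $V_j=\{x\in V':x\lambda_j\in V'\lambda_{<j}\}$. Then
\[\dim V'\lambda=r\dim V'+\sum_{j>r}(\dim V'-\dim V_j).\]
Wedging the relation for $x\in V_j$ with $r-1$ entries of $\lambda_{<j}$ gives $|x|_w|{\wedge\lambda_{\le j}}|_w\le|V'|_w|{\wedge\lambda_{<j}}|_w$. So $h(V_j)\le h(V')-\delta_j$ if $V_j\ne0$. If $V'$ nearly attains $Z(V)$, then $\dim V_j\le e^{-\beta\delta_j}\dim V'$, up to a factor arbitrarily close to 1. Therefore
\[Z(V\lambda)\ge Z(V)\,e^{-\beta h(\lambda)}\bigl(r+1-e^{-\beta h(\wedge\lambda)}\bigr).\]
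If the lemma fails, then for small $\beta$ the multiplier is some $r'>r$. So the span of $\prod_{k,l<n}\lambda_{kl}$ has dimension at least $r'^{\,n^2}$. But each $\lambda_{kl}$ has coordinates, in a suitable basis, that are polynomials of bounded degree in $u_k,v_l$. So this dimension is at most $r^{n^2}n^{O(n)}$, a contradiction.
\end{proof}

\begin{proposition}\label{copies}
Let $E\le B$ be a regular extension of countable differential height fields, and let $(B_i)_{i\in I}$ be copies of $B$. Then $\Frac(\bigotimes_EB_i)$ has a height structure that extends those of the $B_i$, is invariant under permutations of $I$, and makes $\partial$ integral.
\end{proposition}
\begin{proof}
By averaging and compactness, it suffices to treat $R=B_1\otimes_E\dots\otimes_EB_n$ and to ignore invariance. Let $\mathcal V$ be the set of semivaluations $w:R\to\mathbb R\cup\{\infty\}$, trivial on $\Q$, with $w(f\partial g-g\partial f)\ge2\min(w(f),w(g))$ for all $f,g$.
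\begin{claim}
If $0\ne f\in R$, $D_i\in\Div(B_i)$, and $w(f)\ge\sum D_i(w)$ on $\mathcal V$, then $\sum\int D_i\le0$.
\end{claim}
\begin{proof}
Take $W_i\subseteq B_i$ minimal with $f\in\bigotimes W_i$. If a place $w$ of $B_i$ is trivial on $E$, tensoring it with the trivial valuations on the other factors gives an element of $\mathcal V$. Hence $|g|_w\le e^{-D_i(w)}$ for $g\in W_i$.

Next let $w_1,\dots,w_n$ lie over a non-trivial place $v$ of $E$. Their tensor seminorm is a maximum of elements of $\mathcal V$ extending them. To see this when $v$ is logarithmic, extend scalars to $\ov E$ in all possible ways. The tensor seminorm is the maximum of the resulting ones, as the residue characteristic is 0. Each of those is multiplicative \cite{by}, and $\partial$ is contractive for it. When $v$ is transversal, use the maximal unramified extension of $E$ instead. Then $\pi$ is prime in the tensor product of the valuation rings, and $\partial$ preserves this ring.

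Put $\|g\|_{i,v}=\operatorname{ess\,sup}_{w\mid v}|g|_we^{D_i(w)}$ for $g\in W_i$. By the last paragraph, $f$ has tensor seminorm at most 1. Lower $D_i$ on the places non-trivial on $E$, changing its integral arbitrarily little, so that these seminorms are bounded by those of a bundle. They are then decreasing limits of bundle norms. Each such bundle has $\mu_{\max}\le h(W_i)\le-\int D_i$, by Lemma~\ref{basic}(1). In the limit the line $Ef$ has non-negative degree. Now apply Fact~\ref{tensor}.
\end{proof}
Consider the vector lattice of functions on $\mathcal V$ generated by $\sum\Div(B_i)$ and the functions $\min(w(f),D)$ with $D\in\sum\Div(B_i)$. The subspace $\sum\Div(B_i)$ is cofinal in it. By the claim and the Riesz extension theorem, $\sum\int$ extends to a functional that is non-negative on every $\varphi$ satisfying $\varphi+q\,w(f)\ge0$ for some $q>0$ and $0\ne f\in R$. Represent this functional by a measure, and let $D$ increase. We get integrable functions $w(f)$ that satisfy the valuation axioms, make $\partial$ integral, and extend the given structures. They satisfy $m(f):=-\int w(f)\ge0$ for $0\ne f\in R$.

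It remains to restore the product formula. The ring $R$ is a faithfully flat union of regular domains. So an element of $\Frac R$ lies in $R$ if it is integral at every height one prime. By the Riesz theorem again, $m$ extends to a positive functional on the lattice generated by the functions $w(f)$ on these primes. The corresponding valuations are trivial on each $B_i$, and $\partial$ preserves their rings, which are localizations of $R$. Add this functional to the previous one.
\end{proof}

\section{Small extensions}
\begin{definition}
An extension $A/E$ of height fields is \emph{small} if it is finite, or if $A$ is the function field of a curve and there are lattices of defect $o(N)$ on Riemann--Roch spaces $L(D_N)$ with $\deg D_N=N\to\infty$.
\end{definition}
For example, $E(z)/E$ is small if $\hgt(z)=0$.
\begin{lemma}\label{small}
Suppose $E\le B$, and $A\subseteq B$ is small over $E$.
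\begin{enumerate}
\item $A\le B$.
\item Suppose a second height structure on $A$ extends that of $E$, makes $E$ closed, and gives the same lattices defect $o(N)$. Then the two structures agree.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $W$ be a lattice in $A$ of dimension $N$. Let $\lambda$ be an $n$-tuple in $B$ whose first $r$ entries form a basis of its $A$-span, and define $\delta_j$ as in Lemma~\ref{grid}. Filter the kernel of $W^n\to W\lambda$ by the last non-zero coordinate. The graded pieces are lattices on subspaces $W_j\subseteq W$ $(j>r)$, and as before $h(W_j)\le h(W)-\delta_j$. Put $N_j=\dim W_j$ and $N'=\dim W\lambda$, so that $N'+\sum N_j=nN$. Apply closedness to $W\lambda$ and the $W_j$, and add degrees:
\begin{equation}\label{step}
\sum N_j\delta_j\le N'h(\lambda)+nN\df(W).
\end{equation}
By smallness and Riemann--Roch, for any finite tuple $a$ in $A$ and any $\eps>0$ there are arbitrarily large $s$ and lattices $W$ with
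\[\df(W)\le\eps s,\qquad\dim(W\cdot\Q[a]_{\le s})\le(1+\eps)\dim W.\]
When $A/E$ is finite, take $W=A$.

(2) Take $\lambda=(1,f^s)$ with $f\in A$. In deriving \eqref{step}, use one structure for $W\lambda$ and the other for $W_2$. Letting $\eps\to0$ gives $\hgt'(f)\le\hgt(f)$. Conclude by symmetry.

(1) Suppose some tuple $\nu$ generates a lattice over $A$ of negative defect. We may assume $\mu_{\min}\ge h(\nu)+\eta$ with $\eta>0$. If $\nu^s$ has rank $r$, then $h(\wedge\nu^s)\ge rs(h(\nu)+\eta)$ by Fact~\ref{tensor}. Let $\lambda$ consist of the $r$ standard monomials in $\nu^s$, followed by $r$ rational combinations of its entries. We can arrange that $h(\wedge\lambda)\ge h(\wedge\nu^s)-1$. Indeed, at each place the combinations generate the unit ball unless their coefficients lie on a hypersurface of degree $r$, so it suffices to average over a large box of coefficients.

By Fact~\ref{groebner}, $\delta_j=O(s)$, and we can choose $W$ with $N'\le(1+\eps)rN$. Then $\sum(N-N_j)\le\eps rN$, and \eqref{step} gives $h(\wedge\lambda)\le rs(h(\nu)+O(\eps))$. This is a contradiction.
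\end{proof}

For a tuple $z$ of indeterminates, the \emph{canonical} structure on $E(z)$ consists of the Gauss extensions of the places of $E$, together with the $\phi$-adic valuation for each irreducible $\phi\in E[z]$. The latter has mass $h(\phi)$, the height of the tuple of coefficients. On algebraic extensions of $E(z)$ we take the invariant structure. Applying Lemma~\ref{small} one generator at a time gives the following.
\begin{corollary}\label{gauss}
Suppose $E\le B$, and $z$ is a tuple in $B^0$, algebraically independent over $E$. If $A\subseteq B$ is algebraic over $E(z)$, then $A\le B$, and $A$ carries the canonical structure.
\end{corollary}
When $F$ carries several height structures, $F^0$ means the field of elements of height zero in all of them.
\begin{proposition}\label{zeroconst}
Let $F$ be a differential field with a family of height structures making $\partial$ integral. Suppose $C=F^\partial$ is algebraically closed. Then $F^0C\le F$ for each structure, and $F/F^0C$ is regular.
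\end{proposition}
\begin{proof}
Closedness follows from Lemma~\ref{basic}(3) and Corollary~\ref{gauss}. For regularity, pass to a countable elementary substructure and take a weighted sum, so that there is only one height structure. Let $y\in F$ be algebraic over $C(u)$, where $u$ is a tuple in $F^0$, algebraically independent over $C$. Suppose $C(u,y)$ ramifies along an irreducible $\phi\in C[u]$ with $h(\phi)>0$.

Extend $u$ to a transcendence basis $z\subseteq(u,\partial u)$ of $C(u,\partial u)$. The extension $C(u,\partial u)/C(z)$ is defined over $C\cap F^0$, so it is unramified along $\phi$. By Corollary~\ref{gauss}, there is a set of places of positive measure that are $\phi$-adic on $C(z)$ and ramified in $C(u,\partial u,y)$. Let $w$ be such a place.

If $w$ is transversal, then $w(\phi)-w(\pi)=w(\partial\phi)\in\mathbb Z\,w(\phi)$. So $\phi$ is a uniformizer, contradicting ramification. If $w$ is logarithmic, consider the Wronskian of the monomials in $u$ of degree at most $\deg\phi$. It is a non-zero element of $F^0$, so it is a unit almost everywhere. But replacing one monomial by $\phi$ shows that its value is at least $w(\phi)>0$.

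So the branch locus is defined over the algebraically closed field $C\cap F^0$, and hence so is the cover. Thus $C(u,y)=C(u,y')$ with $y'\in F^0$.
\end{proof}

\section{Curves}
In this section, $E\le K$ are countable height fields, and $K=E(X)$ for a smooth projective geometrically connected curve $X$. A closed point of $X$ is \emph{null} if almost no place trivial on $E$ is centered at it. Say that $K$ is \emph{degenerate} if the following holds: whenever $b_1,b_2,\dots$ are the generic points of linearly disjoint, height-preserving copies of $K$ over $E$, the field $E(b_1,b_2,\dots)$ has an element of height zero outside $E$. We give two criteria for degeneracy.

\begin{fact}\label{hodge}
For distinct $p_1,\dots,p_n\in X(E)$, semistable models make $\cH=H^0(X,\Omega(\sum p_i))$ into a bundle over $E$, with the following properties.
\begin{enumerate}
\item $\mu_{\min}(\cH)\ge0$.
\item If $\xi$ is a contractive $E$-linear derivation from $E(X)$ into a valued extension, then $|\eta(\xi)|\le\|\eta\|$ for $\eta\in\cH$.
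\item If $n=2$, the residue at $p_1$ identifies $\cH/H^0(X,\Omega)$ with the trivial line bundle.
\end{enumerate}
\end{fact}
Part (1) is the nefness of the Hodge bundle \cite{kollar}, since a nef line bundle has non-negative heights. Part (2) holds because the logarithmic dualizing sheaf of a semistable model is \'etale locally generated by a form $dy/y$.

\begin{proposition}\label{trans}
Suppose $K\subseteq B$, where $E\le B$ are differential height fields. Suppose $K/E$ is small, $X$ has three null rational points, and $\partial x$ is transcendental over $K$ for some $x\in K$. Then $K$ is degenerate.
\end{proposition}
\begin{proof}
By Lemma~\ref{small}, $K\le K(\partial x)$. Proposition~\ref{copies}, for the zero derivation, gives two copies of $K(\partial x)$ over $K$, and hence two copies of $\partial|_K$. Their difference $\xi$ is a non-zero $E$-linear derivation that takes integral elements to integral elements. At places non-trivial on $E$ it is contractive, by Remark~\ref{kinds}.

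Form $\cH$ from the three null points, and let $r=\dim\cH\ge2$. Then $|\eta(\xi)|_w\le\|\eta\|_w$ almost everywhere. So $\theta(w)=\log\sup_\eta|\eta/dx|_w/\|\eta\|_w$ is at most $w(\xi x)$, and $\int\theta\le0$. For a basis $\eta_i$ of $\cH$ and any $r$ copies $b_j$,
\[\log|\det((\eta_i/dx)(b_j))|_w\le\sum_j\theta_j(w)+\log\|\eta_1\wedge\dots\wedge\eta_r\|_w.\]
The left side has integral zero, and the right side has integral at most zero. So equality holds almost everywhere. Write $[ij]$ for the determinant at $b_i,b_j,b_5,\dots,b_{r+2}$. Then $[12][34]/([13][24])$ has height zero, and is not in $E$.
\end{proof}

\begin{proposition}\label{malm}
Suppose $E\le K$ are differential height fields. Let $\Pi$ be a non-empty finite set of null points of $X$ that contains the poles of $\partial$. Suppose $\partial\mathfrak m_p\not\subseteq\mathfrak m_p$ for all $p\in\Pi$. Then $K$ is degenerate.
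\end{proposition}
Poles of $\partial$ are always null, so the proposition applies whenever $\partial$ has a pole.
\begin{proof}
Let $\cR=\cO(X\setminus\Pi)$. For a place $v$ of $E$, let $\cR_v$ be the set of $f\in\cR$ with $|f|_w\le1$ for almost every $w\mid v$. This ring is stable under $\partial$. Since $\Pi$ is null, we can take $\cR_v=\cR$ for the trivial valuation.
\begin{claim}
For each $f\in\cR$ there is a tuple $a$ in $E$ with $|f|_w\le|a|_w$ almost everywhere.
\end{claim}
\begin{proof}
Take $z\in K$ with a simple zero at each point of $\Pi$. Then $f$ is integral over $E[\partial z/z]$. Also, $w(\partial z/z)$ is at least $0$ at logarithmic places and at least $-w(\pi)$ at transversal ones. This handles the places $v$ where $X,\Pi,z,f,\partial$ have bad reduction, since those divide one of finitely many elements of $E$.

At any other place, $|f|_w>1$ forces the generic point to specialize into $\Pi$. As $\partial z$ is integral, $\partial$ is regular there and $w$ is transversal. Suppose this happens with positive probability. Then two of the copies given by Proposition~\ref{copies} have the same specialization with positive probability. The ideal of the diagonal then generates a non-zero proper $\partial$-stable ideal in a transversal valuation ring, which is impossible.
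\end{proof}
Let $\widehat K$ be the product of the completions of $K$ at the points of $\Pi$. There is a unique $\eps\in\widehat K$ that vanishes at $\Pi$ and satisfies $\partial\eps=1$. Then $\widehat K$ is finite over $E((\eps))$, say of degree $n$. On each of the $n$ branches, $f\in\cR$ has a unique Puiseux expansion
\[f=\sum_\alpha\tilde a_\alpha\eps^\alpha,\qquad a_\alpha\in\ov E,\quad\tilde a=\sum_i\frac{(-\eps)^i}{i!}\partial^ia.\]
The $\tilde a$ are constants, so $\partial$ acts on these expansions as $d/d\eps$. The \emph{order} of $f$ is the largest $q$ such that $a_{-q}\ne0$ on some branch, and the $a_{-q}$ are then its \emph{leading coefficients}.
\begin{claim}\label{lead}
For almost every $v$, elements of $\cR_v$ have integral leading coefficients.
\end{claim}
\begin{proof}
Filter $\cR$ by order, and give it the supremum norms. Differentiation raises the order by 1, and multiplies leading coefficients by a non-zero rational number. So the graded pieces are spanned by the derivatives of finitely many functions. By the previous claim, their degrees are bounded below.

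Suppose some $f$ violates the claim on a set of $v$ of positive measure. Using powers of $f$ and their derivatives, we see that the piece of order $q$ has degree at least $cq$ for all large integers $q$, where $c>0$. So the functions of order at most $d$ have positive slope for large $d$. They have height at most zero, contradicting Lemma~\ref{basic}(1).
\end{proof}
Fix $g\in\cR_v$ of positive integer order $s$, with no leading coefficient equal to zero.
\begin{claim}
Each $f\in\cR_v$ has characteristic polynomial over $\cO_v((\eps))$.
\end{claim}
\begin{proof}
Fix an exponent $\alpha_0$, and write $(\alpha)_i$ for the falling factorial. For rational $c_i$, the expression $\sum_ic_i\,\partial^if\,\partial^{k-i}g$ multiplies the term $\eps^\alpha\eps^\beta$ of $fg$ by $\eps^{-k}\sum_ic_i(\alpha)_i(\beta)_{k-i}$. We want this sum to be 1 at $(\alpha_0,-s)$, and 0 at the finitely many other pairs of exponents with $\alpha+\beta\le\alpha_0-s$. All those pairs have $\alpha<\alpha_0$.

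Use only $i\le i_0$, with $k$ large. Pairs with $\beta\in\mathbb N$ then contribute nothing. After rescaling vectors and coordinates, the vector of any other pair becomes
\[(\alpha)_i\prod_{j=1}^i\frac{1-(j-s)t}{1-(j+\beta)t},\qquad t=1/k.\]
Each coefficient of this series in $t$ is $(\alpha)_i$ times a polynomial in $i$. So it is a combination of the sequences $(\alpha-m)_i$ with $m\in\mathbb N$. The sequences $(\alpha)_i$ for distinct $\alpha$ are linearly independent, being the derivatives of $(1+x)^\alpha$ at $0$. Hence the infinite vector $(\alpha_0)_i$ is not in the $\Q(t)$-span of the others. This remains true after truncating at a large $i_0$, and then after substituting a large $k$. So the $c_i$ exist.

By Claim~\ref{lead}, the product of $a_{\alpha_0}$ and the leading coefficient of $g$ is integral on every branch. Applying this to powers of $f$, and using Gauss's lemma, shows that every $a_\alpha$ is integral. Symmetric functions of the branches then lie in $\cO_v((\eps))$, because $\partial\cO_v\subseteq\cO_v$.
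\end{proof}
Let $F=E(b_1,b_2,\dots)$, and form $\cH$ over $F$ from the points $b_1,b_2$. Write the trace of $\eta\in\cH$ down to $F((\eps))$ as $\sum_{j\ge0}\tau_j(\eta)\eps^j\,d\eps$.
\begin{claim}
$|\tau_j(\eta)|_w\le\|\eta\|_w$ for almost every place $w$ of $F$.
\end{claim}
\begin{proof}
Let $w$ lie over $v$, and work over the completed algebraic closure. By the previous claim, $\cR$ generates a finite algebra over the ring of bounded Laurent series. This algebra defines a finite cover $Y$ of the punctured open unit disc, with a map $Y\to X\setminus\Pi$.

Call $y\in Y$ \emph{bad} if $|f(y)|\le1$ for all $f\in\cR_v$. The norm of $\eps^{s+k}\partial^kg$ is an integral power series whose constant term has absolute value independent of $k$. So it has boundedly many zeros in each disc $|\eps|\le\rho<1$. At a bad point its absolute value is at most $|\eps|^{s+k}$. Letting $k\to\infty$, the number of bad points over this disc is bounded in terms of $v$ and $\rho$. If $v$ is trivial there are none.

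Any preimage of a $b_i$ is bad. The $b_i$ are distinct and have the same distribution over $v$. So almost surely none of them is in the image of $Y$. The trace of $\eta/d\eps$ is then a quotient of bounded series with no poles in the open disc. Its Gauss norm is at most $\|\eta\|_w$ by Fact~\ref{hodge}(2), since $d/d\eps$ is contractive for the Gauss norm. This bounds its coefficients.
\end{proof}
Restrict the $\tau_j$ to $H^0(X,\Omega)$, whose dual has $\mu_{\max}\le0$. A non-zero wedge of these restrictions has norm at most 1, and hence exactly 1, almost everywhere. By Cramer's rule, there is a non-trivial relation $\sum c_j\tau_j=0$ on $H^0(X,\Omega)$ with $c_j\in E^0$. By Serre duality, some $f\in\cR$ has principal part $\sum c_j\eps^{-j-1}$. The residue theorem gives
\[f(b_1)-f(b_2)=-\sum c_j\tau_j(\eta)\]
for any $\eta\in\cH$ with residue 1 at $b_1$. By Fact~\ref{hodge}(3), $f(b_1)-f(b_2)$ is integral almost everywhere, so it has height zero.
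\end{proof}

\section{Indiscernible covers}\label{s6}
In this section we prove the main technical result.
\begin{definition}
A \emph{clean pair} is a regular extension $B/E$ of differential fields, with countably many height structures on $B$, such that $\partial$ is integral and $E\le B$ for each of them, and $B^0B^\partial\subseteq E$.
\end{definition}
\begin{theorem}\label{covers}
Let $B/E$ be a clean pair and $A\subseteq B$ a countable differential subfield. For $l\in\Q$, let $v_l$ be a countable tuple in $E$ and $y_l$ a finite tuple in $B$. Suppose that:
\begin{itemize}
\item $(v_l,y_l)_l$ is indiscernible over $A$ for the differential field structure and the heights;
\item the locus of $A$ over $E$ is defined over $\Q(v_l)$;
\item the locus of $y_l$ over $EA(y_{l'}:l'\ne l)$ is defined over $A(v_l)$.
\end{itemize}
Then $y_l$ has non-negative defect over $EA$ for each height structure. If $y_l$ is algebraic over $EA$, then it lies in $EA$.
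\end{theorem}
For the first assertion, apply Proposition~\ref{copies} to a countable subpair to get copies $A_k,y_{kl}$, and use Lemma~\ref{grid}. The second assertion takes the rest of the section. Suppose that $y_l$ is a single algebraic element of degree greater than 1.

We will find a branch divisor that moves with $l$, and show that almost no place meets it. Intersecting its copies gives small curves, to which the previous section applies. This produces new constants or new elements of height zero, contradicting cleanness.

\subsection{The array}
Replace $E$ by the differential field generated by the $v_l$, and $B$ by $EA(y_l:l\in\Q)$. By stability of differentially closed fields, permutations of the indices act on $B$. Replace the heights by one weighted sum, and average it over permutations. On a given tuple the average is a finite convex combination that involves the original structure, so the pair remains clean.

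Now apply Proposition~\ref{copies} and average again. We get a differential height field $T$ generated by $A_k,v_l,y_{kl}$, invariant under permutations of the \emph{rows} $k$ and of the \emph{columns} $l$. Index both by $\mathbb Z$, and give $\ov T$ the invariant structure.

For a set $I$ of non-negative row and column indices, let $T_I$ be the differential field generated by the data whose indices are negative or in $I$. Put $M=T_\varnothing$, $R_k=T_{\{k\}}$ for a row, and $S_l=T_{\{l\}}$ for a column. Given finitely many elements, we can move their indices outside $I$ to unused negative indices. This gives the following.
\begin{enumerate}
\item[(A1)] $T/T_I$ is regular, and $T_I\perp_{T_{I\cap J}}T_J$.
\item[(A2)] Let $Z$ be a set of places defined in terms of $\ov{T_I}$. Suppose a condition on finitely many elements holds almost everywhere on $Z$ after every such move. Then it holds almost everywhere on $Z$. (Approximate $Z$ using finitely many elements.)
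\item[(A3)] In particular, almost every place that is non-trivial on $T_I$ and on $T_J$ is non-trivial on $T_{I\cap J}$.
\end{enumerate}
Permutations also supply the copies needed in Lemma~\ref{basic}(2). So a field generated by some of the $R_k$ and $S_l$ is closed in its compositum with further ones, and likewise for algebraic closures. Elements of $\ov{S_1}$ are copied to other columns by isomorphisms over $\ov M$.

Choose a finite tuple $u$ in $A$ such that the minimal polynomial of $y_l$ is defined over $\Q(u,v_l)$. Let $U$ be a smooth affine model of $M(u_k)$. The $y_{kl}$ define covers of $U$ whose fiber products are geometrically irreducible. Geometric fundamental groups are finitely generated, so these covers are not all \'etale over one open set. Hence the branch locus of the $l$th cover has an $S_l$-irreducible component $D_l$ that is not defined over $\ov M$. Choose the $D_l$ symmetrically.

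Let $d_l\in E\cap S_l$ generate the field of definition of $D_l$, and let $V$ be its locus over $M$. Then $D_l$ spreads out to a divisor $\cD\subseteq U\times V$ that dominates both factors. A place \emph{hits $\cD$} if it is trivial on $R_k$ and on $M(d_l)$, and its center on $U\times V$ lies in $\cD$. A \emph{$(k,l)$-place} is a place that is trivial on $R_k$ and on $S_l$, but not on $R_kS_l$. By (A3), the sets of $(k,l)$-places are almost disjoint.

\subsection{Almost no place hits the branch divisor}
\begin{claim}\label{codim}
Almost every $(k,l)$-place is centered at a height one prime of $R_k\otimes_MS_l$.
\end{claim}
\begin{proof}
Otherwise there are an algebraically independent $r$-tuple $x$ in $R_k$ and a prime $I_l\subseteq S_l[x]$ of height at least 2, such that the integral $\nu$ of $w(I_l)$ over the $(k,l)$-places is positive. Let $W$ be the lattice of polynomials of degree at most $d$ over $S_1\cdots S_m$ that vanish on the varieties of $I_1,\dots,I_m$.

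By Fact~\ref{groebner}, each $I_l$ imposes $O(d^{r-2})$ linear conditions of height $O(d)$. Take $m=\lfloor cd^2\rfloor$ with $c$ small. Then $W$ has at least half the dimension of the space of all polynomials of degree at most $d$, and $\mu(W)\ge-O(d)$. But $h(W)\le O(d)-m\nu$. For large $d$ this contradicts closedness.
\end{proof}
\begin{claim}\label{phi}
Let $P$ be $\ov{T^0}$ or $\ov{T^\partial}$, and suppose $d_l\in\ov{MP}$. Then $d_l\in\ov{M(z)}$ for a tuple $z$ in $P\cap\ov{S_l}$, algebraically independent over $M$, with the following property. The hypersurfaces $\phi(z)=0$ over $\ov{R_k}$ that correspond to $\cD$ are not defined over $P$.
\end{claim}
\begin{proof}
Infinitely many $d_{l'}$ are algebraic over $P$ and one finite tuple from $M$. So $d_l$ is algebraic over $P$ and finitely many $d_{l'}$, which we may take with $l'<0$. The locus of these tuples over $P$ is invariant under permutations of the rows and of the remaining columns. So it is defined over $P\cap\ov{E\cap S_l}$. Choose $z$ in this field, algebraically independent over $M'=E\cap M$, with $d_l\in\ov{M'(z)}$. It remains independent over $M$.

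Normalize $\phi$ to have a coefficient 1. Its coefficients lie in $\ov{M'(u_k)}$, and not all in $\ov{M'}$, since $\cD$ dominates $V$. Suppose they lie in $P$. Then their minimal polynomials over $M'(u_k)$ have coefficients in $B^0$ or in $B^\partial$, identifying $B$ with row $k$. By cleanness these lie in $E\cap M'(u_k)=M'$, a contradiction.
\end{proof}
If $z$ consists of constants and the $\phi$-adic valuation is logarithmic, then $\phi$ divides $\partial\phi$, so $\phi$ has constant coefficients. Thus Claim~\ref{phi} implies:
\begin{equation}\label{nolog}
\text{if }d_l\in\ov{MT^\partial},\text{ then no height one prime of }R_k\otimes_MS_l\text{ over }\cD\text{ is logarithmic.}
\end{equation}
\begin{claim}\label{null}
Almost no place hits $\cD$.
\end{claim}
\begin{proof}
By (A2), almost every place that is trivial on $M(d_l)$ but not on $S_l$ is trivial on $R_k(d_l)$. So we need only consider $(k,l)$-places.

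Lemma~\ref{grid} gives $R_kS_l\le R_kS_l(y_{kl})$, so this extension carries the invariant structure, by Lemma~\ref{small}. By Claim~\ref{codim}, almost every $(k,l)$-place that hits $\cD$ has a ramified extension to $R_kS_l(y_{kl})$. This extension has positive conditional measure. By Remark~\ref{kinds}, almost all these places are therefore logarithmic.

A constant of $R_kS_l$, viewed as a rational function of the row, is determined by its values at negative rows. So it lies in $R_kS_l^\partial$. If one of our places were non-trivial on such a constant, then $\cD$ would be a component of a divisor defined over $MS_l^\partial$, contradicting \eqref{nolog}. By (A2), almost all our places are trivial on the constants $C$ of the compositum of all the $R_k$ and $S_l$.

Take a non-zero function $f_{kl}$ vanishing on $\cD$, in the $\Q$-span of $\alpha_k\beta_l$, where $\alpha_k$ and $\beta_l$ are tuples in $R_k$ and $S_l$. Let $\nu$ be the integral of $w(f_{kl})$ over our places. Let $\lambda=\prod_{k<n}\alpha_k\prod_{l<n}\beta_l$, and let $N$ be the dimension of its $C$-span. The Wronskian of a basis taken from $\lambda$ has absolute value at most $|\lambda|_w^N$ everywhere.

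Replacing the factor $\alpha_k\beta_l$ by $f_{kl}$ gives a subspace of dimension at least $cN$, with $c>0$ independent of $n$. At one of our $(k,l)$-places, $|\lambda|_w=1$, and a basis adapted to this subspace bounds the Wronskian by $|f_{kl}|_w^{cN}$. The product formula gives $cn^2\nu\le h(\lambda)=O(n)$. So $\nu=0$.
\end{proof}

\subsection{Reduction to curves}
Replace $u_k$ by a generator of the field of definition of the fiber $\cD_{u_k}\subseteq V$. This does not affect $d_l$ or the places that hit $\cD$. Let $r=\dim U$. Shrink $U$ so that no fiber $\cD_u$ is all of $V$. Then any $r+1$ of the $D_l$ have empty intersection. Let $G_l$ be a tuple containing 1 that generates $\cO_U(D_l)$.

By Claim~\ref{null} and dominated convergence, for each $\delta>0$ there are tuples $a$ in $R_k$ and $a_l$ in $S_l$, containing 1, with
\begin{equation}\label{poles}
\log|G_l|_w\le\log|a|_w+\log|a_l|_w+e_l(w),\qquad e_l\ge0,\quad\int e_l\le\delta.
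\end{equation}
\begin{claim}\label{transfer}
Let $p$ be an isolated point of $D_1\cap\dots\cap D_r$, and let $l>r$. Then $|G_l(p)|_w\le1$ at almost every place that is trivial on $T_{\{1,\dots,r\}}$ and on $S_l$.
\end{claim}
\begin{proof}
Let $\nu$ be the integral of $\log|G_l(p)|_w$ over these places. Write $G_J=\prod_{l\in J}G_l$, and similarly $a_J$. By the Nullstellensatz and symmetry, there is a tuple $H$ in $M[U]$, containing 1, such that each $G_I$ with $|I|=r+1$ lies in the span of the $HG_J$ with $J\subsetneq I$.

Over $S_1\cdots S_{2m}$, let $W_0$ be the lattice generated by the $HG_J$ with $J\subseteq\{1,\dots,2m\}$ and $|J|\le r$, each divided by the ideal of $a_J$. Its dimension is $O(m^r)$, and its slope is at least $-O_\delta(1)$. Let $W\supseteq W_0$ be generated in the same way with the additional tuples $G_IG_l$, where $I\subseteq\{1,\dots,m\}$, $|I|=r$, and $m<l\le2m$. It spans the same space. By \eqref{poles}, $h(W)\le2m\delta+O_\delta(1)$.

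For each such $I$, let $p_I$ be a copy of $p$. Map $W$ to the direct sum of the fibers of $\cO(\sum_{l\in I}D_l)$ at the $p_I$. A generator has non-zero $I$-component only if its index set contains $I$. So each generator has at most one non-zero component. Comparing the images of the two lattices gives
\[\deg W-\deg W_0\ge\sum_I\int\Bigl(\max_{l>m}\log\frac{|G_l(p_I)|_w}{|a_l|_w}-\log|H(p_I)|_w\Bigr)\ge\binom mr\bigl(m\nu-O_\delta(1)\bigr).\]
The last step uses (A3). Closedness gives $\mu(W)\le h(W)$, so letting $m\to\infty$ yields $\nu=O(\delta)$. Hence $\nu=0$.
\end{proof}
The map $u\mapsto\cD_u$ is generically injective, hence generically immersive. So through a generic point of $D_1$ there pass $r-1$ further generic members of the family, such that all $r$ meet transversally there. The negative columns are Zariski dense in $V$. We therefore get a curve $X$ over $\ov M$, a component of an intersection of $r-1$ negative columns, and a point $b\in X\cap D_1$ that is generic on $X$. The images of $b$ under permutations of negative indices and conjugation over $S_1$ are Zariski dense in $D_1$. We call them the \emph{translates} of $b$. Thus
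\begin{equation}\label{dense}
d_1\text{ is algebraic over }M\text{ and finitely many translates of }b.
\end{equation}
By Claim~\ref{transfer} and (A2), for any generic points $b'\in X\cap D_1$ and $b''\in X\cap D_2$,
\begin{equation}\label{diag}
\text{almost no place induces the valuation of the diagonal on }\ov M(b',b'').
\end{equation}

Fix an infinite, coinfinite set $J$ of positive columns with $1\notin J$. Let $E'$ be any field that contains the $\ov{S_l}$ for $l\in J$ and over which $b$ is transcendental. Then $E'(b)/E'$ is small. Indeed, take functions $g_l$ on $X$ with a simple pole at the copy $b_l$, and with other poles bounded by a fixed divisor. By \eqref{diag} they satisfy an estimate like \eqref{poles}. So $N$ of them, with finitely many fixed functions, generate a lattice of defect at most $N\delta+O_\delta(1)$.

Let $L$ be the finite extension of $S_1$ fixed by the stabilizer of $\ov{M(b)}$ in $\operatorname{Gal}(\ov{S_1}/S_1)$.
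\begin{claim}
The derivation is integral on $L$.
\end{claim}
\begin{proof}
At a transversal place $w$ of $\ov{S_1}$, the inertia group is procyclic. Let $\sigma$ be the generator such that $\sigma f/f$ reduces to $\zeta(w(f)/w(\pi))$, where $\zeta$ is a fixed isomorphism from $\Q/\mathbb Z$ to the roots of unity. If the claim fails, there is a conjugate $b'$ of $b$, algebraically independent from $b$ over $M$, such that $\sigma b=b'$ on a set of places of positive measure.

Let $E'$ be the algebraic closure of the compositum of the columns in $J$. By Lemma~\ref{small}(1), $E'(b)$ is closed in $E'(b,b')$, and in $E'(b,b'_l)$ for $1\ne l\notin J$. By Lemma~\ref{small}(2), the pairs $(b,b')$ and $(b,b'_l)$ carry the same height structure over $\ov M$.

If $w$ is trivial on $M$, then $b$ and $b'$ lie on $X$ and have the same specialization. For $b$ and $b'_l$ this has measure zero, by (A3) at closed points and by \eqref{diag} at the generic point.

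So we may assume $w(a)=1$ for a fixed $a\in M$. This confines us to a set of finite measure. The restriction of $\sigma$ to $\ov M$ now depends only on the restriction of $w$. Let $x$ be a transcendental coordinate of $b$, and $x'$ the corresponding coordinate of $b'$. The condition
\[\frac{x'_l-\sigma m}{x-m}\text{ reduces to }\zeta\bigl(w(x-m)/w(\pi)\bigr)\text{ for all }m\in\ov M\]
has the same positive measure for every $l\notin J$. So it holds for two indices $l,l'>1$ at once on a set of positive measure. There we have $w(x'_l-x'_{l'})>w(x'_l-m)$ for all $m\in\ov M$. Call this event $Y_{ll'}$.

By (A2), the inequality also holds on $Y_{ll'}$ when $m=x'_{l''}$ for any third index. So for fixed $l$ the events $Y_{ll'}$ are pairwise almost disjoint. They have equal measure, which must therefore be zero.
\end{proof}
\begin{claim}\label{dich}
Either $b\in\ov{MT^0}$, or $\ov{M(b)}$ contains a constant transcendental over $M$.
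\end{claim}
\begin{proof}
Let $M_1=L\cap\ov M$. Let $K_1\subseteq L$ be generated over $M_1$ by the field of definition of the set of conjugates of $b$ over $L$. It is the function field of a curve over $M_1$, and $\ov{K_1}=\ov{M(b)}$. Its diagonal also satisfies \eqref{diag}. Let $E'$ be the compositum of the copies $L_l$ for $l\in J$. Then $E'\le E'L$ are differential height fields. The field $K=E'K_1$ is small over $E'$, and has infinitely many null rational points. Take $x\in K_1\setminus M_1$.

If $\partial x$ is transcendental over $K$, apply Proposition~\ref{trans}. Otherwise $K(\partial x)$ is a differential function field of one variable. If $\partial$ has a pole there, apply Proposition~\ref{malm}. In either case some copy of $b$ is algebraic over $T^0$ and other columns. Moving those columns into $M$ gives the first alternative.

If $\partial$ has no pole, the copies in the columns of $J$ give infinitely many rational points $p$ with $(\partial f)(p)=\partial(f(p))$. The Riemann--Roch space of a sum of such points is $\partial$-stable. Its basis dual to evaluation at suitable further such points consists of constants. Moving the columns into $M$ gives the second alternative.
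\end{proof}

\subsection{End of the proof}
Suppose first that $b\in\ov{MT^0}$. By \eqref{dense}, $d_1\in\ov{MT^0}$. Claim~\ref{phi} gives a tuple $z$ of height zero and a polynomial $\phi$ with $h(\phi)>0$. By Corollary~\ref{gauss}, every extension of the $\phi$-adic valuation to $\ov{R_k}(z,d_1)$ has positive mass. One of them hits $\cD$, contradicting Claim~\ref{null}.

So the second alternative of Claim~\ref{dich} holds. By \eqref{dense}, $d_1\in\ov{M(c_1,\dots,c_s)}$ for algebraically independent constants $c_i$, each interalgebraic over $M$ with a translate $b^i$ of $b$. Let $E'$ be generated by $R_k$ and the columns in $J$, and put $K=E'(d_1,c_1,\dots,c_s)$. This is a differential height field.

By \eqref{nolog}, $\cD$ gives a transversal divisorial valuation on $K$. After reordering, it is trivial on $E'(c_2,\dots,c_s)$. Let $E''$ be the algebraic closure of that field in $K$. Applying Lemma~\ref{small}(1) to $b^2,\dots,b^s$ in turn, over algebraic closures, gives $E''\le K$. Our valuation is a closed point $p$ of the curve $K/E''$ with $\partial\mathfrak m_p\not\subseteq\mathfrak m_p$. It is null by Claim~\ref{null}. By Proposition~\ref{malm}, applied to $p$ and the poles of $\partial$, the field $K$ is degenerate over $E''$.

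By Lemma~\ref{small}, the fields $\ov{E''(b^1_l)}$ for $1\ne l\notin J$ contain height-preserving copies of $K$. So some $b^1_l$ is algebraic over $T^0$ and data with other indices. Moving those into $M$ gives $b\in\ov{MT^0}$, which we have excluded. This proves Theorem~\ref{covers}.\qed

\section{Free extensions}\label{s7}
We now turn Theorem~\ref{covers} into a statement about pure fields. Let $\cC$ be the constants of a universal differential field. Recall that a differential field is linearly disjoint from $\cC$ over its own constants. We use the following properties of internality; see \cite[Section~7.4]{pillay}.
\begin{fact}\label{internal}
Let $F/E$ be a regular extension of differential fields. Let $N$ be the field of elements of $F$ whose type over $E$ is internal to $\cC$. Let $Z\supseteq E$ be differentially closed, with $Z\perp_EF$. Then $N=F\cap Z\cC$, and $F$ is algebraically independent from $Z\cC$ over $N$.
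\end{fact}
\begin{remark}\label{degree}
Let $k$ be a differential field, and $S$ a field of constants that is regular over $k^\partial$. Then $kS$ has a height structure with $\partial$ integral and $(kS)^0=k$. Take a transcendence basis $s$ of $S/k^\partial$, and use the prime divisors of $\prod_s\mathbb P^1_k$, weighted by the sum of their partial degrees. Then extend invariantly.
\end{remark}
\begin{definition}
A \emph{basic pair} is one of the following:
\begin{enumerate}
\item[(I)] A clean pair $B/E$ in which $B^0$ is differentially closed.
\item[(II)] A regular extension $B/E$ of differential fields that is internal to $\cC$ and has $B^\partial\subseteq E$.
\end{enumerate}
Let $\cB_0$ be the class of base changes of the underlying field extensions.
\end{definition}
By Fact~\ref{internal} and Remark~\ref{degree}, a pair of type II is clean for a height structure with $B^0=E$. Trivial extensions are of type II, and so is $k(t)/k$ with $\partial t=1$.

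\begin{definition}
Let $\cB\supseteq\cB_0$ be a class of regular extensions closed under base change. A \emph{$\cB$-chain} for $B/E$ is a chain of fields, closed under non-empty unions and intersections, whose least member is $E$ and whose greatest member contains $B$. We require that each \emph{step} $L\subset L'$, that is, each pair of consecutive members, has a \emph{witness} $K'/K\in\cB$ with
\[K\subseteq L,\qquad K'\subseteq L',\qquad K'\perp_KL,\qquad B\perp_{K'}L'.\]
Let $\langle\cB\rangle$ be the class of extensions that have a $\cB$-chain. Members of $\langle\cB_0\rangle$ are called \emph{free}.
\end{definition}
Chains need not be well-ordered. Still, each element outside $E$ enters the chain at some step.
\begin{lemma}\label{chains}
\begin{enumerate}
\item $BL/L$ is regular for each member $L$ of a $\cB$-chain. The locus of a finite tuple from $B$ changes only at finitely many steps.
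\item $\langle\cB\rangle$ is closed under subpairs and base change.
\item $\langle\langle\cB\rangle\rangle=\langle\cB\rangle$. In particular, $\langle\cB\rangle$ is closed under composition.
\item An ultraproduct of members of $\langle\cB_i\rangle$ has a chain whose witnesses are ultraproducts of members of $\cB_i$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Fix a finite tuple. Consider the members at and above which its locus is geometrically irreducible. Going down, the dimension stabilizes, so the intersection $L$ of these members is one of them. If $L$ is a union of smaller members, the locus is defined over one of those. If $L$ is the top of a step, irreducibility descends through the regular witness. So $L=E$. Each change of locus now lowers the dimension.

(2) For a subpair $B'/E'$, prepend the step $E'\subseteq E$ with a trivial witness. For a base change, take $E'$ independent from the whole chain over $E$, and form composita.

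(3) Choose a $\cB$-chain for each witness $K'/K$, algebraically independent over $K'$ from all the other fields involved. Adjoin its members to $L$ in turn, and keep them in all later members. The witness conditions follow from transitivity of independence and (1). Closing under intersections may add steps, but no locus changes there, so they have trivial witnesses.

(4) Take the ultraproduct of the sets of steps, and close under unions. Each element enters at one of these steps, and linear disjointness is first-order.
\end{proof}

\begin{proposition}\label{abs}
Let $F$ be a differential field with countably many height structures making $\partial$ integral. If $C=F^\partial$ is algebraically closed, then $F/F^0C$ is free.
\end{proposition}
\begin{proof}
Take a differentially closed $Z\supseteq F^0$ with $Z\perp_{F^0}F$. Extend each structure canonically to $FZ$, using a transcendence basis of $Z/F^0$. The valuation rings are localizations of $\cO_w\otimes_{F^0}Z$ or of $F\otimes_{F^0}Z$, so $\partial$ stays integral. Also $(FZ)^0=Z$. Let $C'=\ov{(FZ)^\partial}$ and $F'=FZC'$. By Proposition~\ref{zeroconst}, $F'/ZC'$ is basic of type I.

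Let $N$ be as in Fact~\ref{internal} for $F/F^0$. Then $N=F\cap ZC'$ is relatively algebraically closed in $F$, so $F\perp_NZC'$. By Proposition~\ref{zeroconst}, $N/F^0C$ is basic of type II. Use the chain $F^0C\subseteq N\subseteq ZC'\subseteq F'$.
\end{proof}

\begin{proposition}\label{limit}
Let $S$ be an algebraically closed field and $(k_j)$ a chain of fields. Suppose each $k_j\cap S$ is algebraically closed and $k_j\perp_{k_j\cap S}S$. Then $\bigcap_j(k_jS)$ is free over $(\bigcap_jk_j)S$.
\end{proposition}
\begin{proof}
Let $T=\bigcup k_jS$. Form the differential field freely generated by $T$ over the constants $S$, and let $\hat k_j$ be the differential subfield generated by $k_j$. Put $k=\bigcap k_j$, $\hat k=\bigcap\hat k_j$, and $F=\bigcap\hat k_jS$. We have $\hat k_j\perp_{k_j}T$, and hence $\hat k\perp_kT$. So our extension is a subpair of $F/\hat kS$.

By Remark~\ref{degree}, each $j$ gives a height structure on $F$. For this family, $F^0=\hat k$ and $F^\partial=S$. If the chain has a countable coinitial subchain, apply Proposition~\ref{abs}. Otherwise, for each $a\in F$, the locus of $(a,\partial a,\dots)$ over $\hat k_j$ is eventually constant, and so is defined over $\hat k$. Since $a\in\hat k_jS$, its type over $\hat k$ is internal to $\cC$. By Proposition~\ref{zeroconst}, $F/\hat kS$ is basic of type II.
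\end{proof}

A \emph{family} is a morphism $X\to Y$ of affine $\Q$-varieties with geometrically integral fibers and $Y$ integral. A \emph{definable class} consists of the extensions $E(X_a)/E$ with $E\models\theta(a)$, for a fixed family and a fixed formula $\theta$. We require it to be closed under base change. Call $\cB$ \emph{admissible} if it is the union of $\cB_0$ and finitely many definable classes.

Let $(x_l)$ be a quantifier-free indiscernible sequence in an extension $B/E$, indexed by an ordinal greater than $\omega$. Let $E_x$ be the field of definition of the locus of $x_{\le\omega}$ over $E$. The \emph{increment} of the sequence is $E_x(x_{\le\omega})/E_x(x_{<\omega})$. It depends only on the quantifier-free type.

\begin{theorem}\label{increment}
Let $\cB$ be admissible and $B/E\in\langle\cB\rangle$. If a quantifier-free indiscernible sequence in $B/E$ is long enough, in terms of the length of its tuples, then its increment is in $\langle\cB\rangle$.
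\end{theorem}
\begin{proof}
Take a $\cB$-chain. We may assume that its members other than $E$ are algebraically closed. Encode the chain, its witnesses, and their derivations and heights in one structure, using relations $h(\lambda)<q$ for rational $q$. Add Skolem functions. The requirements on this structure are conditions on the complete types of finite tuples.

By the Erd\H os--Rado method \cite[Lemma~7.2.12]{tz}, we may therefore replace the structure by the Skolem hull of an indiscernible sequence $(x_l)_{l\in\Q}$. Write $A_\circ$ for the part of $A$ in the hull of the $x_l$ with $l\ne0$. Let $S$ be this part of the top field.

Let $l_n$ increase to $0$. The locus of a finite tuple from $B_\circ$ over $E(x_{l_0},\dots,x_{l_n})$ stabilizes as $n$ grows. By indiscernibility, adding $x_0$ does not change it either. So the increment is a subpair of $B/EB_\circ$, and it suffices to find a chain for that.

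Let $L$ be any member of the chain, and let $a$ be a finite tuple in $L$. Moving the index $0$ slightly to the left or to the right moves $a$ into $S$. For one of the two directions, the step at which $a$ enters does not go up, so $a$ stays in $L$. The move can be chosen to fix any given finite tuple from $S$. Consequently
\begin{equation}\label{twosided}
S\perp_{L_\circ}L\qquad\text{and}\qquad S\perp_{L_\circ B_\circ}LB.
\end{equation}
Consider the chain formed by $EB_\circ$, the fields $LS$, and their intersections. By \eqref{twosided}, $B\perp_{LB_\circ}LS$, so the step $EB_\circ\subseteq ES$ has a trivial witness. A step $LS\subset\bigcap_{L'\supsetneq L}L'S$ is free by Proposition~\ref{limit}. Any other step comes from a step $L\subset L'$ with a witness $K'/K$.

If the step $L\subset L'$ is not in the smaller hull, then $L'_\circ=L_\circ$. By \eqref{twosided}, $K'B_\circ/KB_\circ$ is a base change of $K'/K$, and is a witness.

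If the step is in the smaller hull, elementarity gives $S\perp_{L_\circ K'_\circ}LK'$ and $B_\circ\perp_{K'_\circ}K'$. So $K'B_\circ/KK'_\circ B_\circ$ is a base change of $K'/KK'_\circ$, and satisfies the independence conditions for a witness. If $K'/K$ is in a definable class, then $K'=KK'_\circ$. Otherwise $K'/K$ is a base change of a basic pair $B'/E'$, and $K'/KK'_\circ$ is a base change of $B'/E'B'_\circ$.

It remains to see that $B'/E'B'_\circ$ is basic. The locus of a finite tuple $y$ from $B'$ over $E'B'_\circ$ is defined over $A(v)$, where $A\subseteq B'_\circ$ is a finitely generated differential field and $v$ is a tuple in $E'$. Include in $v$ the field of definition of the locus of $A$ over $E'$. Moving the index $0$ through a small interval gives a sequence $(v_l,y_l)$ with $y_l\in B'_\circ$ for $l\ne0$. Theorem~\ref{covers} applies, so $B'/E'B'_\circ$ is closed and regular. The other conditions are inherited. Finish by Lemma~\ref{chains}(3).
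\end{proof}

\section{Ultraproducts}
In this section we show that $\langle\cB\rangle$ is an elementary class. A star denotes an ultraproduct. Heights in an ultraproduct take values in $\mathbb R^*$. For a convex subgroup $I\subseteq\mathbb R^*$, let $F_I=\{f\in F:\hgt(f)\in I\}$.
\begin{proposition}\label{scales}
Let $F$ be a differential subfield of an ultraproduct of differential fields with height structures, with $C=F^\partial$ algebraically closed. Suppose $h(1,f^2,\partial f)-2\hgt(f)\in I_0$ for all $f\in F$. Then $F/F_{I_0}C$ is free.
\end{proposition}
\begin{proof}
For $I\supseteq I_0$, $F_I$ is a relatively algebraically closed differential subfield. Use the chain of fields $F_IC$ and their intersections. If $I\subset I'$ are consecutive, rescaling the heights makes $F_{I'}$ a differential height field with $(F_{I'})^0=F_I$. By Proposition~\ref{abs}, $F_{I'}/F_IC_{I'}$ is free, and $F_{I'}C/F_IC$ is a base change of it. The remaining steps are free by Proposition~\ref{limit}.
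\end{proof}
\begin{corollary}\label{families}
\begin{enumerate}
\item If the $X_{a_i}$ belong to one family, then $\prod E_i(X_{a_i})$ is free over $E^*(X_{a^*})$.
\item If $B_i/E_i$ is regular and $E_i'B_i/E_i'$ is a base change, then $\prod E_i'B_i$ is free over $E'^*B^*$.
\end{enumerate}
\end{corollary}
\begin{proof}
(1) Map $X_{a_i}$ generically finitely to $\mathbb P^r$, with bounded degree and branch locus. Give $\ov{E_i}(X_{a_i})$ the invariant extension of the degree structure on $\mathbb P^r$. Use the derivation $\sum c_jx_j\,\partial/\partial x_j$, with $c_j\in\ov\Q$ linearly independent over $\Q$. Its constants are $\ov{E_i}$, and it fails to be integral only over the branch locus, by a bounded amount. Apply Proposition~\ref{scales} with $I_0$ the finite numbers, so that $F_{I_0}=(\prod\ov{E_i})(X_{a^*})$. Then pass to a subpair.

(2) Let $k_i$ be the differential field freely generated by $E'_i$ over the constants $E_i$. Treat $B_i$ as constants, and give $k_iB_i$ the structure of Remark~\ref{degree}. For $F=(\prod k_iB_i)\ov{B^*}$ and $I_0=0$, we have $F_{I_0}C=k^*\ov{B^*}$. Our extension is a subpair of $F/k^*\ov{B^*}$.
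\end{proof}
\begin{theorem}\label{ultra}
If $\cB$ is admissible, then $\langle\cB\rangle$ is closed under ultraproducts. Hence it is axiomatized by universal sentences.
\end{theorem}
\begin{proof}
By Lemma~\ref{chains}, we need only treat ultraproducts of members of $\cB$. Corollary~\ref{families}(1) handles the definable classes. A basic pair is a directed union of countable basic subpairs, each with a single height structure obtained as a weighted sum. So by Corollary~\ref{families}(2), it suffices to treat an ultraproduct $B^*/E^*$ of such pairs. For type II, adjoin the algebraic closure of the constants, apply Proposition~\ref{scales}, and pass to a subpair.

For type I, apply Proposition~\ref{copies} in each factor. This gives a field $T$ generated by a long sequence of copies $B_\iota$. We repeatedly use the following observation: if a subfield is invariant under a group of automorphisms that fixes a tuple, then the locus of the tuple over that subfield is defined over the fixed field.

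The observation gives $B_\iota\perp_{B^0}T^0$. So each element of $B_\iota\cap T^0T^\partial$ is internal to $\cC$ over $B^0$. Since $B^0$ is differentially closed, it lies in $B^0B^\partial\subseteq E$ by Fact~\ref{internal}. By the observation again,
\begin{equation}\label{orth}
B_\iota\perp_EE\,T^0T^\partial.
\end{equation}

Now let $F$ be generated by the ultraproducts $B^*_\iota$ and the algebraic closure $C$ of the constants of their compositum. Let $P$ be generated by $C$ and the elements of $F$ of height zero. By Proposition~\ref{scales}, $F/P$ is free. Permutations of the indices extend to automorphisms of $F/P$. So the sequence $(B_\iota^*)$ has a free increment, by Theorem~\ref{increment}.

Put $A=B^*_\omega\cap PB^*_{<\omega}$. Apply the observation to the automorphisms induced by permutations that fix $\omega$ and preserve the set of finite indices. It shows that $B^*_\omega/A$ is a subpair of the increment, so it is free.

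Let $k_n$ be the algebraic closure of the compositum of the $B^*_\iota$ with $n\le\iota<\omega$. By symmetry, $A\subseteq\bigcap k_n\ov P$. Also $\bigcap k_n=\ov{E^*}$, and $k_n\perp_{k_n\cap\ov P}\ov P$ by the observation. By \eqref{orth}, $A/E^*$ is a subpair of $\bigcap k_n\ov P/\ov{E^*}\,\ov P$. So it is free by Proposition~\ref{limit}. Thus $B^*_\omega/E^*$ is free.
\end{proof}

\section{Definability}\label{s9}
Within a family, the varieties with free function field form a type-definable class. We need a definable class, so we enlarge the class of free extensions one family at a time.
\begin{theorem}\label{class}
There is a universally axiomatized class $\cF$ of regular extensions with the following properties.
\begin{enumerate}
\item $\cF$ contains the free extensions, and is closed under base change and composition.
\item If $B/E\in\cF$ and $B_0/E_0$ is an elementary substructure, then $B/EB_0\in\cF$.
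\item For each family $X\to Y$ there is a formula $\theta$ such that $E(X_a)/E\in\cF$ if and only if $E\models\theta(a)$.
\end{enumerate}
\end{theorem}
\begin{proof}
We build an increasing sequence of admissible classes $\cB_s$, and an increasing sequence of finite sets $\Sigma_s$ of universal sentences, with $\langle\cB_s\rangle\models\Sigma_s$. Then $\cF$ will be the class of models of $\bigcup\Sigma_s$. We add the axioms for regularity one at a time, and carry out two further kinds of task, each countable in number.

\emph{Families.} Let $X\to Y$ be a family with generic point $\eta$. Take a maximal set $\cE$ of finite extensions $E$ of $\Q(\eta)$ such that $\Sigma_s$ remains true after the base changes of the $E(X_\eta)/E$ are added to $\cB_s$. It exists because, by Lemma~\ref{chains}(1), a failure of $\Sigma_s$ involves only finitely many witnesses. By maximality, $\cE$ is closed under subfields and conjugation.

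Let $Y'$ be a connected Galois \'etale cover of an open subset of $Y$. Let $\cB(Y')$ be obtained from $\cB_s$ by adding the definable class of those $E(X_a)/E$ for which the decomposition group of $a$ has its fixed field in $\cE$.

We claim that $\langle\cB(Y')\rangle\models\Sigma_s$ for some $Y'$. If not, take an ultraproduct of counterexamples, as the open set shrinks and the function field of $Y'$ exhausts $\ov{\Q(\eta)}$. By Lemma~\ref{chains}, Corollary~\ref{families}, and Theorem~\ref{ultra}, we get a counterexample whose new witnesses have the form $E(X_\eta)/E$, where every finite subextension of $E/\Q(\eta)$ is in $\cE$. For a finitely generated counterexample, these fields $E$ can be taken finitely generated. This contradicts the choice of $\cE$.

Put $\cB_{s+1}=\cB(Y')$. By maximality of $\cE$, if $E(X_\eta)/E$ is in $\langle\cB_{s+1}\rangle$, then it is in the new definable class. By compactness, there are an open set $Y_0\ni\eta$ and a universal sentence $\sigma$ true in $\langle\cB_{s+1}\rangle$, such that every $E(X_a)/E\models\sigma$ with $a\in Y_0(E)$ is in the new definable class. Add $\sigma$ to $\Sigma_s$.

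This makes membership in $\cF$ definable over $Y_0$. Noetherian induction gives (3). It also shows that each finitely generated member of $\cF$ lies in some $\langle\cB_s\rangle$, which gives (1).

\emph{Increments.} Suppose that $B_0/E_0\preceq B/E$, and that $B/EB_0$ violates some $\sigma\in\Sigma_s$. This is witnessed by finite tuples $x$ in $B$, $u$ in $B_0$, and $v$ in $E$, by finitely many polynomial equations and inequations among them, and by the linear independence of certain subtuples of $x$ over $EB_0$. There are countably many such patterns.

Given a pattern, let $\tau_n$ be the following existential sentence. There are $u$ and $(x_l,v_l)_{l<n}$ satisfying the equations and inequations, such that the specified subtuples of $x_l$ have no non-trivial relation whose coefficients are polynomials over $E$, of degree at most $n$, in $u$ and $x_{<l}$. By elementarity, $B/E$ satisfies every $\tau_n$: choose the $(x_l,v_l)$ successively in $B_0$.

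If every $\tau_n$ held in some member of $\langle\cB_s\rangle$, then compactness would give an arbitrarily long indiscernible sequence $(u,x_l,v_l)$ whose increment violates $\sigma$. This contradicts Theorem~\ref{increment}. So we can add some $\neg\tau_n$ to $\Sigma_s$. Doing this for every $\sigma$ and every pattern gives (2).
\end{proof}

\section{The field}\label{s10}
Fix $(K_0,v)$ as in Theorem~\ref{intro}. Inside its completion, build countable fields $K_0\subseteq K_1\subseteq\cdots$ with $K_{m+1}/K_m\in\cF$, subject to the following requirement.
\begin{quote}
Suppose $K_n(X)/K_n\in\cF$, and $\psi$ is a quantifier-free formula of valued fields over $K_n$ that defines a Zariski dense subset of $X$ in $\mathrm{ACVF}$. Then for arbitrarily large $m$ we have $K_{m+1}=K_m(x)$, where $x$ is a generic point of $X$ over $K_m$ that satisfies $\psi$.
\end{quote}
Such points exist in the completion, which is algebraically closed, because a definable set of full dimension has interior and $K_m$ is countable. Put $K=\bigcup K_m$.

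Let $\K$ be an ultrapower of $K$, with its nonstandard stages $\K_m$, and put $C=\K_0$. Then $\K/C\in\cF$, and $C$ is dense in $\ov\K$. By Theorem~\ref{class}(3) and Corollary~\ref{families}(1), the requirement transfers to $\K$, with the conclusion that $x$ is generic over $\K_m$, satisfies $\psi$, and has $\K/\K_m(x)\in\cF$.

\begin{definition}
A subfield $A\subseteq\K$ is \emph{strong} if $A\cap C$ is algebraically closed, $A\perp_{A\cap C}C$, and $\K/AC\in\cF$.
\end{definition}
By Theorem~\ref{class}, elementary substructures of $(\K,C)$ are strong, and strong subfields remain strong in ultrapowers of $\K$. The next two lemmas hold both for the structure $(\K,C)$ and for $(\K,C,v)$.

\begin{lemma}\label{qe}
Any isomorphism $A\to A'$ between strong substructures of two ultrapowers $\K,\K'$ is elementary.
\end{lemma}
\begin{proof}
By induction on formulas, it suffices to extend the map to an embedding of $\K$ into an ultrapower of $\K'$, with strong image.

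First extend it to $AC$. An element $c\in C\setminus A$ is transcendental over $A$. By density, its quantifier-free type as an element of a valued field is realized in $C'\setminus A'$, after passing to a saturated ultrapower. Then extend to the algebraic closure of $(A\cap C)(c)$, and repeat. So we may assume $C\subseteq A$.

Put $B=\K$, so that $B/A\in\cF$. Identify $A$ with $A'$, and assume that $A$ lies in some stage of $\K'$. Every such stage is regular over $A$. Consider a finite tuple $x$ in $B$ and a quantifier-free formula $\psi$ over $A$ that holds of $x$ and does not mention $C$. Choose a stage $\K'_m$ and a copy $x'$ of $x$ that is generic over it, satisfies $\psi$, and has $\K'/\K'_m(x')\in\cF$.

Take an ultraproduct over the pairs $(x,\psi)$. This gives an ultrapower $\K''$ of $\K'$, a stage $N=\prod\K'_m$, and an embedding of $B$ into $\K''$ with $B\perp_AN$. Consider
\[BC''\subseteq BN\subseteq\prod\K'_m(x')\subseteq\K''.\]
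The first step is a base change of $N/AC''$, which is in $\cF$ because $A$ is strong. The last step is an ultraproduct of members of $\cF$. For the middle step, put $G=\Frac(\K'\otimes_AB)$. Then $G/\K'\in\cF$, so $G^*/\K''B\in\cF$ by Theorem~\ref{class}(2). The middle step is isomorphic to a subpair of this. So $B$ is strong in $\K''$.
\end{proof}

\begin{lemma}\label{amalgam}
Let $M\preceq\K$, and take an ultrapower $M^*\preceq\K^*$. If $M\preceq B\preceq M^*$, then the type of $\K\cup B$ is determined by the field, or valued field, $\K B$ together with its subfields $C$ and $C_B=B\cap C^*$.
\end{lemma}
\begin{proof}
We have $\K\perp_{MC}(MC)^*$. Hence $\K\perp_{BC}BC^*$, and so $\K B\perp_{CC_B}C^*$. Since $\K/MC\in\cF$, Theorem~\ref{class}(2) gives $\K^*/(MC)^*\K\in\cF$. The extension $(MC)^*\K/BC^*\K$ is a base change of $(MC)^*/BC^*$, which is in $\cF$ because $B$ is strong. So $\K B\,\ov{CC_B}$ is strong. Isomorphisms of fields and of valued fields extend to algebraic closures, so Lemma~\ref{qe} applies.
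\end{proof}

\begin{theorem}\label{main}
The pair $(K,K_0)$ is stable, $(K,K_0,v)$ is NIP, and $K$ contains non-squares arbitrarily close to 1.
\end{theorem}
\begin{proof}
Suppose $\varphi(a_i,b_j)\iff i<j$ in an ultrapower $M$ of $(K,K_0)$. Let $a,b\in M^*$ be the limits of these sequences. The iterated ultrapower $M^{**}$ contains two natural copies of $M^*$, which are linearly disjoint over $M$. By Lemma~\ref{amalgam}, the automorphism of their compositum that exchanges them is elementary. But $\varphi(a,b)$ holds when $a$ is taken in one copy and $b$ in the other, and fails when the copies are exchanged. So $(K,K_0)$ is stable.

Now add the valuation. Let $M\preceq\K$ be countable, with $\K$ highly saturated. A type over $\K$ that is finitely satisfiable in $M$ is realized in a countable $B$ as in Lemma~\ref{amalgam}. So it is determined by the type of an enumeration of $B$ over $M$, and by its $\mathrm{ACVF}$-type over $\K$. The latter is finitely satisfiable in $M$. As $\mathrm{ACVF}$ is NIP, there are at most $2^{\aleph_0}$ possibilities. The independence property would give $2^{2^{\aleph_0}}$ such types for some countable $M$ \cite[Chapter~2]{simon}. So $(K,K_0,v)$ is NIP.

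Finally, for any $\gamma$ there is an $m$ with $K_{m+1}=K_m(t)$, where $t$ is transcendental and $v(t-1)>\gamma$. Since $K/K_{m+1}$ is regular, $t$ is not a square in $K$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{by} I. Ben Yaacov. Tensor products of valued fields. \emph{Bull. Lond. Math. Soc.} 47, 2015.
\bibitem{gvf} I. Ben Yaacov, P. Destic, E. Hrushovski, and M. Szachniewicz. Globally valued fields: foundations. arXiv:2409.04570.
\bibitem{chm} L. Caporaso, J. Harris, and B. Mazur. Uniformity of rational points. \emph{J. Amer. Math. Soc.} 10, 1997.
\bibitem{cm} H. Chen and A. Moriwaki. \emph{Arakelov geometry over adelic curves}. Lecture Notes in Math. 2258, Springer, 2020.
\bibitem{cfty} G. Conant, J. Freitag, C. Terry, and J. Ye. Progress on the stable fields conjecture. arXiv:2611.31356.
\bibitem{df} S. Dembner and C. Franklin. $\mathbb C(t)$ has the strict order property. arXiv:2611.30227.
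\bibitem{hhj} Y. Halevi, A. Hasson, and F. Jahnke. Definable V-topologies, henselianity and NIP. \emph{J. Math. Log.} 20, 2020.
\bibitem{hr} E. Hrushovski. A new strongly minimal set. \emph{Ann. Pure Appl. Logic} 62, 1993.
\bibitem{hubner} K. H\"ubner. Logarithmic differentials on discretely ringed adic spaces. arXiv:2009.14128.
\bibitem{dp6} W. Johnson. Dp-finite fields VI: the dp-finite Shelah conjecture. arXiv:2005.13989.
\bibitem{fp} W. Johnson. Henselianity in NIP $\mathbb F_p$-algebras. arXiv:2111.02095.
\bibitem{noeth} W. Johnson. Dp-finite and Noetherian NIP integral domains. arXiv:2302.03315.
\bibitem{source} W. Johnson. Translating between NIP integral domains and topological fields. arXiv:2504.10927.
\bibitem{jtwy} W. Johnson, C.-M. Tran, E. Walsberg, and J. Ye. The \'etale-open topology and the stable fields conjecture. \emph{J. Eur. Math. Soc.} 26, 2024.
\bibitem{cxf} W. Johnson and J. Ye. Curve-excluding fields. arXiv:2303.06063.
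\bibitem{strong} W. Johnson and J. Ye. Strongly stable fields. arXiv:2610.41430.
\bibitem{kollar} J. Koll\'ar. Projectivity of complete moduli. \emph{J. Differential Geom.} 32, 1990.
\bibitem{ly} N. Looper and J. W. Yap. Uniform boundedness of small points on abelian varieties over function fields. arXiv:2603.23396.
\bibitem{pillay} A. Pillay. \emph{Geometric stability theory}. Oxford University Press, 1996.
\bibitem{simon} P. Simon. \emph{A guide to NIP theories}. Cambridge University Press, 2015.
\bibitem{temkin} M. Temkin. Metrization of differential pluriforms on Berkovich analytic spaces. arXiv:1410.3079.
\bibitem{tz} K. Tent and M. Ziegler. \emph{A course in model theory}. Cambridge University Press, 2012.
\bibitem{yuan} X. Yuan. Big line bundles over arithmetic varieties. \emph{Invent. Math.} 173, 2008.
\bibitem{zhang} S. Zhang. Positive line bundles on arithmetic varieties. \emph{J. Amer. Math. Soc.} 8, 1995.
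\end{thebibliography}
\end{document}
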